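\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem*{theorema}{Main Theorem}
\newtheorem*{cora}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\first}{first}
\DeclareMathOperator{\last}{last}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Phase transitions for Kleinian groups]{Phase transitions of homological growth rates for finitely generated Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pressure function which compares word length with hyperbolic displacement in a finitely generated Kleinian group. For every non-elementary group, in every dimension and for every finite generating set, we prove that it is real analytic except possibly at the Poincar\'e exponent. In dimension three the behaviour at this point detects the geometry. Convex cocompact groups have no phase transition, geometrically finite groups with cusps have one of finite order, and geometrically infinite groups have one of infinite order. For the fibre of a closed fibred hyperbolic $3$-manifold we find a singularity of Kosterlitz--Thouless type and compute its constant.
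\end{abstract}
\maketitle

\section{Introduction}

By a Kleinian group we mean a discrete group of isometries of the hyperbolic space $(\HH^N,d)$, $N\ge2$. In this paper $G$ is a finitely generated non-elementary Kleinian group, and $S$ is any finite symmetric generating set of $G$. An element $g\in G$ has two natural sizes, its word length $|g|$ and its displacement $\|g\|=d(o,go)$ at a base point $o$. They are comparable if and only if $G$ is convex cocompact. The joint distribution of the two sizes, and so that of the homological growth rate $\|g\|/|g|$, is described by the {\it pressure function}
\[
P(\beta)=\inf\{t\in\RR\colon Z(\beta,t)<\infty\},\qquad Z(\beta,t)=\sum_{g\in G}e^{-\beta\|g\|-t|g|}.
\]
It does not depend on $o$. A {\it phase transition} is a point at which $P$ is not real analytic. We write $\delta$ for the Poincar\'e exponent of $G$, the abscissa of convergence of $Z(\cdot,0)$.

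Kesseb\"ohmer and Stratmann \cite{KS} analyzed the pressure for geometrically finite groups which are essentially free. Jaerisch and Takahasi \cite{JT} did so for Fuchsian groups generated by the side-pairings of an admissible fundamental domain with even corners. In both works the regularity of the multifractal spectrum is deduced from that of $P$, and the regularity of $P$ comes from an explicit Markov map on the limit set. This leaves two basic questions. Can a general Kleinian group have phase transitions away from $\delta$? And what does the transition at $\delta$ say about the group? The following theorem answers the first question in all dimensions and the second in dimension three.

\begin{theorema}
Let $G$ be a finitely generated non-elementary Kleinian group acting on $\HH^N$, with any finite symmetric generating set.
\begin{itemize}
\item[(a)] The pressure function $P$ is real analytic on $\RR\setminus\{\delta\}$. If $G$ is convex cocompact, then $P$ is real analytic on $\RR$. Otherwise $P>0$ on $(-\infty,\delta)$ and $P=0$ on $[\delta,\infty)$, so that there is exactly one phase transition.
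\item[(b)] If $G$ is geometrically finite and has cusps, of maximal rank $k_{\max}$, then
\[
\lim_{\beta\nearrow\delta}\frac{\log P(\beta)}{\log(\delta-\beta)}=\max\Big\{1,\frac1{2\delta-k_{\max}}\Big\}.
\]
\item[(c)] If $N=3$ and $G$ is geometrically infinite, so that $\delta=2$, then there exists $\nu>0$ such that for all $\beta<2$ close to $2$,
\[
0<P(\beta)\le\exp\big(-(2-\beta)^{-\nu}\big).
\]
\item[(d)] Let $Y$ be a closed orientable hyperbolic $3$-manifold which fibres over the circle with connected fibre, and let $G$ be the fundamental group of the fibre. Let $\lambda>1$ be the stretch factor of the monodromy, and let $\omega$ be the harmonic $1$-form representing the primitive integral class of the fibration. Then
\[
\lim_{\beta\nearrow2}\sqrt{2-\beta}\,\log P(\beta)=-\frac{\pi\,\|\omega\|_{L^2(Y)}\log\lambda}{\sqrt{8\vol(Y)}}.
\]
\end{itemize}
\end{theorema}

We call the limit in (b) the {\it order} of the transition. It measures the rate at which $P$ vanishes. We make no claim about the limits of higher derivatives of $P$ at $\delta$.

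\begin{cora}
A finitely generated non-elementary Kleinian group acting on $\HH^3$ is geometrically infinite if and only if its pressure function has a phase transition of infinite order.
\end{cora}

Let us compare the Main Theorem with earlier work. The graph of $P$ is a Manhattan curve. For word hyperbolic groups, Cantrell and Tanaka proved that Manhattan curves of hyperbolic metrics quasi-isometric to a word metric are $C^1$ \cite{CT1}. They also proved analyticity for pairs of word metrics and for pairs of strongly hyperbolic metrics \cite{CT2}. The convex cocompact case of (a) is within reach of their methods, and is included for completeness. In the presence of cusps, Kao \cite{Kao} proved analyticity for certain pairs of hyperbolic surfaces. Reyes and Wang \cite{RW} and Kim, Oh and Zimmer \cite{KOZ} proved $C^1$ regularity for relatively Anosov groups. In all these results the lengths being compared are quasi-isometric. Here they are not, and (a) needs no bound on the distortion of the orbit. It applies to degenerate surface groups, whose orbit maps extend to Cannon--Thurston curves, and to Kleinian groups in higher dimensions which are not finitely presented.

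Two types of phase transition were found in \cite{KS}, according to whether or not $P$ is differentiable at $\delta$. Only the differentiable type occurs in \cite{JT}. By (b) both types have finite order, as do the transitions of intermittent interval maps in \cite{PS}. For a Fuchsian group with a cusp the order is $1/(2\delta-1)$. Hence $P$ is not $C^2$ if $\delta>3/4$, which settles in this range a point left open in \cite{JT}. Parts (c) and (d) exhibit a third type. The law $P(\beta)\approx\exp(-c/\sqrt{2-\beta})$ in (d) has the form of the Kosterlitz--Thouless singularity of the planar XY model \cite{Kos}. It is caused by the diffusion of geodesics along the ends of $\HH^3/G$. This diffusion also underlies the work of Bishop and Jones \cite{BJ2} on Hausdorff gauges, and that of Boulanger \cite{Bou} on orbit counting by heat kernels.

\subsection*{Methods of proofs and structure of the paper}
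We have no Markov map on the limit set, and shortest words need not give quasi-geodesics in $\HH^N$. In Section~\ref{s2} we show that a shortest word with growth rate above a given $\alpha>0$ still has many vertices from which it moves away at linear speed in both directions. Every other shortest word for the same element passes close to these vertices. On the other hand, by discreteness there are only $O(e^{(N-1)\alpha n})$ elements of length $n$ with growth rate below $\alpha$. For small $\alpha$ they are negligible wherever $P>0$.

In Section~\ref{s3} we cut words at such vertices, in the spirit of Kesten's decomposition of self-avoiding walks into irreducible bridges. A variant of Cannon's cone type argument \cite{Cannon} then yields a graph with finitely many vertices and countably many edges. As in \cite{CF,CT2}, this graph may have several components. We show that one of them carries the pressure on a whole interval, which gives (a).

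Section~\ref{s4} treats geometrically finite groups. In Section~\ref{s5} we show that, for a geometrically infinite group, geodesic loops of word length at most $W$ visit a portion of the thick part whose volume is polynomial in $\log W$. A bound on the Green function shows that confinement to volume $V$ lowers the exponent by at least a constant times $V^{-2}$. This gives (c). For fibre groups the loss is computed from the invariance principle.

\subsection*{Notation}
We write $a\ll b$, or $a=O(b)$, if $|a|\le Cb$ with $C$ depending only on $G$, $S$ and data fixed beforehand. We write $a\asymp b$ if $a\ll b\ll a$. The point $o$ is taken in the convex hull of the limit set. Put
\[
s=\max(\{1\}\cup\{\|a\|\colon a\in S\}),\qquad m(r)=\max\{|g|\colon\|g\|\le r\}.
\]
By discreteness $m(r)$ is finite and $\#\{g\colon\|g\|\le r\}\ll e^{(N-1)r}$. The Gromov product is $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. For each $z\in\HH^N$, the function $\varrho_z(x,y)=e^{-(x|y)_z}$ satisfies the triangle inequality \cite{NS}.

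\section{Shortest paths seen in hyperbolic space}\label{s2}

In Sections~\ref{s21} and \ref{s22} we compare paths in the Cayley graph with hyperbolic lines. In Section~\ref{s23} we recall how to multiply group elements without cancellation, and we locate the zeros of $P$.

\subsection{Bottlenecks}\label{s21}
A {\it path} of length $n$ is a sequence $g_0,\dots,g_n$ in $G$ with $g_{k-1}^{-1}g_k\in S$. It is {\it shortest} if $|g_0^{-1}g_n|=n$. We write $p_k=g_ko$ and call the segments $[p_{k-1},p_k]$ its {\it steps}. A step {\it crosses} a point $\tau$ of a line $\ell\subset\HH^N$ if its orthogonal projection to $\ell$ contains $\tau$.

\begin{lemma}\label{cross}
For $0<a\le1$ put $H(a)=\log(2s/a)+2s$. For every path of length $n$ and every line $\ell$ there is a set $E\subset\ell$ of measure at most $an$ such that any step crossing a point $\tau\in\ell\setminus E$ lies within distance $H(a)$ of $\tau$.
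\end{lemma}
\begin{proof}
Let $r=\log(2s/a)$. Let $E$ be the union of the projections of the steps at distance at least $r$ from $\ell$. Each of these projections has length at most $s/\cosh r\le a$. Any other step lies within $r+2s$ of every point which it crosses.
\end{proof}

\begin{lemma}\label{neck}
For $\varepsilon\in(0,1]$ and $R>0$ there exists $B>0$ with the following property. Suppose that a path $g_0,\dots,g_n$ and an index $i$ satisfy
\[
d(p_j,p_k)\ge\varepsilon(k-j)-R\quad\text{whenever }j\le i\le k.
\]
Then every shortest path from $g_0$ to $g_n$ passes within word distance $B$ of $g_i$.
\end{lemma}
\begin{proof}
Let $H=H(\varepsilon/4)$, and let $q_0,q_1,\dots$ be the orbit points of the shortest path. Let $l_1$ be the last index such that $d(q_{l_1},p_j)\le2H$ for some $j\le i$. Let $l_2\ge l_1$ be the first index such that $d(q_{l_2},p_k)\le2H$ for some $k\ge i$. Fix such $j$ and $k$. Then $l_2-l_1\le k-j+2m(2H)$.

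Apply Lemma~\ref{cross} to a line through $p_j$ and $p_k$ and to the two subpaths $p_j,\dots,p_k$ and $q_{l_1},\dots,q_{l_2}$. Let $\tau\in[p_j,p_k]$ be at distance more than $3H$ from both ends. Then both subpaths cross $\tau$. If $\tau$ were in neither exceptional set, some $q_l$ and some $p_{j'}$ would be within $H$ of $\tau$, and necessarily $l_1<l<l_2$. This contradicts the choice of $l_1$ if $j'\le i$, and that of $l_2$ if $j'\ge i$. Therefore
\[
\varepsilon(k-j)-R-6H\le\frac\varepsilon4\big(2(k-j)+2m(2H)\big),
\]
which bounds $k-j$. The vertex with index $l_1$ is within word distance $m(2H)+k-j$ of $g_i$.
\end{proof}

\subsection{Good indices}\label{s22}
Given $\varepsilon$ and $R$, an index $i$ of a path is {\it good} if
\begin{align}
d(p_i,p_k)&\ge\varepsilon|k-i|-R&&\text{for all }k,\label{G1}\\
(p_j|p_k)_{p_i}&\le R&&\text{for all }j\le i\le k.\label{G2}
\end{align}
The next statement is a two-sided form of the Pliss lemma. It is false for paths which are not shortest.

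\begin{prop}\label{good}
For every $\alpha\in(0,1]$ there exist $\varepsilon\in(0,\alpha)$ and $R>0$ such that every shortest path of length $n$ has at least $(d(p_0,p_n)-\alpha n)/s$ good indices.
\end{prop}
\begin{proof}
Put $\varepsilon=\alpha/8$, $H=H(\alpha/2)$ and $D=d(p_0,p_n)$. We may assume $D>0$. Identify the line through $p_0$ and $p_n$ with $\RR$ so that the projections $\pi_k$ of the points $p_k$ satisfy $\pi_0=0$ and $\pi_n=D$. The functions
\[
\last(\tau)=\max\{k\colon\pi_k\le\tau\}\ \ (\tau\ge0),\qquad\first(\tau)=\min\{k\colon\pi_k\ge\tau\}\ \ (\tau\le D)
\]
are non-decreasing with values in $[0,n]$. By the Hardy--Littlewood maximal inequality for their Stieltjes measures, all $\tau\in(0,D)$ outside a set of measure $4\varepsilon n$ satisfy
\[
\last(\tau+r)-\last(\tau)\le r/\varepsilon,\qquad\first(\tau)-\first(\tau-r)\le r/\varepsilon\qquad(r>0).
\]
After removing also the set $E$ of Lemma~\ref{cross}, a set of measure at least $D-\alpha n$ remains. Each fibre of $\last$ in $(0,D)$ has measure at most $s$. So it suffices to show that $i=\last(\tau)$ is good for each remaining $\tau$.

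Put $i'=\first(\tau)$. Both $p_i$ and $p_{i'}$ are ends of steps crossing $\tau$, so they are within $H$ of $\tau$. As the path is shortest, $|i-i'|\le m(2H)$. Since $\first(\pi_k)\le k\le\last(\pi_k)$ wherever these are defined,
\[
\pi_k-\tau\ge\varepsilon(k-i)\ \text{ for }k>i,\qquad\tau-\pi_k\ge\varepsilon(i'-k)\ \text{ for }k<i'.
\]
This gives \eqref{G1} for a suitable $R$. Now let $j\le i\le k$. If $k-i$ or $i-j$ is at most $m(2H)+1/\varepsilon$, then $(p_j|p_k)_{p_i}\le s(m(2H)+1/\varepsilon)$. Otherwise $\pi_j\le\tau-1$ and $\pi_k\ge\tau+1$. The angle between $p_j$ and $p_k$ at $\tau$ is then bounded below by an absolute constant, and so $(p_j|p_k)_{p_i}\le H+O(1)$.
\end{proof}

\subsection{Products without cancellation}\label{s23}
The following construction is standard, compare \cite{BJ}.

\begin{lemma}\label{concat}
There exist $C_0\ge1$ and a map $g\mapsto\hat g$, defined for $\|g\|\ge C_0$, such that $\hat g=aga'$ with $|a|,|a'|\le C_0$, and every product $h=\hat g_1\cdots\hat g_k$ satisfies the following.
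\begin{itemize}
\item[(a)] $\big|\|h\|-\sum_i\|g_i\|\big|\le C_0k$ and $|h|\le\sum_i|g_i|+C_0k$.
\item[(b)] The points $\hat g_1\cdots\hat g_io$ lie within $C_0$ of points of $[o,ho]$ which occur in this order.
\item[(c)] The element $h$ and the integer parts of the $\|g_i\|$ determine $(g_1,\dots,g_k)$ up to $C_0^k$ possibilities.
\item[(d)] If $G$ is convex cocompact, then $|h|\ge\sum_i|g_i|-C_0k$.
\end{itemize}
\end{lemma}
\begin{proof}
In the closed ball $\overline{\HH^N}$ choose open neighbourhoods $V^\pm\Subset U^\pm$ of two limit points, such that $U^+$ and $U^-$ have disjoint closures. Every orbit closure contains the limit set. So finitely many translates of $V^+$ cover the closed ball, and likewise for $V^-$. Hence we can pick $a,a'$ from a fixed finite set with $ago\in V^+$ and $(ga')^{-1}o\in V^-$. If $\|g\|$ is large, then $\hat g=aga'$ satisfies $\hat go\in U^+$ and $\hat g^{-1}o\in U^-$.

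Thus the broken geodesic through the points $\hat g_1\cdots\hat g_io$ has long pieces and uniformly bounded Gromov products at its corners. This gives (a) and (b). By (b), applied to $\hat g_i\cdots\hat g_k$, the point $\hat g_io$ lies in a ball of bounded radius determined by this product and the integer part of $\|g_i\|$. This gives (c) by induction. In the convex cocompact case, (b) and the Morse lemma give $|\hat g_i\cdots\hat g_k|\ge|\hat g_i|+|\hat g_{i+1}\cdots\hat g_k|-O(1)$, and (d) follows.
\end{proof}

By an {\it annulus} of radius $T\ge C_0$ we mean the set $\{g\colon T\le\|g\|<T+1\}$. For a subset $A$ of an annulus, $\langle\hat A\rangle$ denotes the semigroup generated by $\{\hat g\colon g\in A\}$.

\begin{lemma}\label{annulus}
Let $\beta\in\RR$ and $t\ge0$. If $G$ is convex cocompact, any $t\in\RR$ is allowed. If a subset $A$ of an annulus satisfies
\begin{equation}\label{heavy}
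\sum_{g\in A}e^{-\beta\|g\|-t|g|}>C_0e^{C_0(|\beta|+|t|)},
\end{equation}
then $\sum_{h\in\langle\hat A\rangle}e^{-\beta\|h\|-t|h|}=\infty$.
\end{lemma}
\begin{proof}
By Lemma~\ref{concat}, the sum over the set of products of $k$ factors is at least the $k$th power of the ratio of the two sides of \eqref{heavy}.
\end{proof}

\begin{lemma}\label{zero}
The function $P$ is finite, convex and non-increasing, and it is positive on $(-\infty,\delta)$. If $G$ is not convex cocompact, then $P=0$ on $[\delta,\infty)$.
\end{lemma}
\begin{proof}
The first three properties follow from $0\le\|g\|\le s|g|$ and H\"older's inequality. If $\beta<\delta$, the sums of $e^{-\beta\|g\|}$ over annuli are unbounded. So \eqref{heavy} holds for some annulus and some $t>0$, and $P(\beta)>0$. If $\beta>\delta$, then $P(\beta)\le0$, and $P(\delta)\le0$ by continuity. If $G$ is not convex cocompact, then $\liminf_{|g|\to\infty}\|g\|/|g|=0$. In this case $Z(\beta,t)=\infty$ for all $t<0$.
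\end{proof}

\section{A Markov structure and analyticity of the pressure}\label{s3}

In Section~\ref{s31} we factor a class of words uniquely into primes. In Section~\ref{s32} we recognize the normal forms among them by a graph with finitely many vertices. In Section~\ref{s33} we attach an analytic function to each component of this graph, and in Section~\ref{s34} we show that one component determines $P$.

Fix a compact interval $I\subset(-\infty,\delta)$. Choose $\alpha\in(0,1/2]$ so small that the open set
\[
\mathcal U=\{(\beta,t)\colon t>3\alpha(N-1+|\beta|)\}
\]
contains $(\beta,P(\beta))$ for all $\beta\in I$. If $G$ is convex cocompact, we allow any compact interval $I$, choose $3\alpha<\liminf\|g\|/|g|$, and put $\mathcal U=\RR^2$. In either case
\begin{equation}\label{slow}
\sum_{\|g\|\le3\alpha|g|}e^{-\beta\|g\|-t|g|}<\infty\quad\text{for }(\beta,t)\in\mathcal U.
\end{equation}
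Let $\varepsilon$ and $R$ be given by Proposition~\ref{good}. Put $R_1=4R+2$, and fix an integer $L\ge1$ with
\begin{equation}\label{L}
\frac{\varepsilon L}2\ge R_1+2R+2,\qquad\sum_{l\ge L}e^{R_1+s-\varepsilon l/2}\le\frac{e^{-R}}4.
\end{equation}

\subsection{Regular words}\label{s31}
A word $x=x_1\cdots x_n$ in the alphabet $S$ defines the path $g_k=x_1\cdots x_k$. An index $i\in[L,n-L]$ is {\it straight} if the inequality in \eqref{G2} holds for $i-L\le j\le i\le k\le i+L$. A {\it chain} is a set of straight indices
\[
L=i_0<i_1<\dots<i_r=n-L\qquad(r\ge0)
\]
such that each $i_q$ satisfies the inequality in \eqref{G1} for $i_{q-1}-L\le k\le i_{q+1}+L$. Here $i_{-1}=i_0$ and $i_{r+1}=i_r$. A word is {\it regular} if it has a chain. It is not required to be shortest.

The condition on $i_q$ becomes weaker when its neighbours move closer. Hence the union of two chains is a chain, and every regular word has a largest chain. A regular word is {\it prime} if its largest chain has exactly two elements.

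If the last $2L$ letters of $x$ are the first $2L$ letters of $y$, let $x*y$ be the word obtained by overlapping them. Chains of $x$ and $y$ join to a chain of $x*y$. Conversely, a chain containing $i\le i'$ restricts to a chain of the subword between the indices $i-L$ and $i'+L$. It follows that {\it every regular word of length greater than $2L$ is a $*$-product of primes in exactly one way}, namely by cutting along its largest chain. For a regular word put
\[
[x]=x_{L+1}\cdots x_{n-L}\in G,
\]
so that $[x*y]=[x][y]$.

\begin{lemma}\label{global}
If $i$ belongs to a chain of a word, then
\begin{align}
d(p_i,p_k)&\ge\tfrac\varepsilon2|k-i|-R_1&&\text{for all }k,\label{W1}\\
(p_j|p_k)_{p_i}&\le R+1&&\text{for }j\le i\le k,\label{W2}\\
\varrho_{p_i}(p_l,p_k)&\ll e^{-\varepsilon(l-i)/2}&&\text{for }i\le l<k.\label{W3}
\end{align}
\end{lemma}
\begin{proof}
We first show that if \eqref{W1} holds on an interval of indices containing $i$, then so do \eqref{W2} and \eqref{W3}. Indeed, $(p_l|p_{l+1})_{p_i}\ge d(p_i,p_l)-s$, and the triangle inequality for $\varrho_{p_i}$ gives \eqref{W3}. By \eqref{L} it also gives $\varrho_{p_i}(p_{i+L},p_k)\le e^{-R}/4$ for $k>i+L$, and the same bound holds on the left. Since $i$ is straight, we obtain $\varrho_{p_i}(p_j,p_k)\ge e^{-R}/2$, and \eqref{W2} follows.

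We prove \eqref{W1} by induction on $|k-i|$, for all $i$ in the chain at once. By symmetry let $k>i$. Let $i'$ be the largest element of the chain not exceeding $\min\{k,i+L\}$. Let $i''$ be its successor, or $i''=n$ if there is none. The inequality in \eqref{G1} holds at $i'$ on $[i,i'']$, and hence so does \eqref{W2}. Therefore
\[
d(p_i,p_l)\ge d(p_i,p_{i'})+d(p_{i'},p_l)-2(R+1)\ge\varepsilon(l-i)-R_1\quad\text{for }i'\le l\le i''.
\]
If $k\le i''$ we are done. Otherwise $i''$ is in the chain and $i+L<i''<k$. By induction, \eqref{W1} and hence \eqref{W2} hold at $i''$ on $[i,k]$. So
\[
d(p_i,p_k)\ge\varepsilon(i''-i)-R_1+\tfrac\varepsilon2(k-i'')-R_1-2(R+1),
\]
and \eqref{W1} follows from \eqref{L}.
\end{proof}

\begin{lemma}\label{prime}
If $x$ is a shortest word and is prime, then $\|[x]\|\le\alpha|[x]|+O(1)$.
\end{lemma}
\begin{proof}
Let $n$ be the length of $x$. A good index in $(L,n-L)$ could be added to the chain $\{L,n-L\}$. So there are at most $2L+2$ good indices, and Proposition~\ref{good} applies.
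\end{proof}

\subsection{A graph with finitely many vertices}\label{s32}
Fix an order on $S$, and order words first by length and then lexicographically. The {\it normal form} of $g\in G$ is the least word representing $g$. Subwords of normal forms are normal forms. Let $\mathscr R$ be the set of regular normal forms. For $u\in\mathscr R$ put
\[
\mathscr F(u)=\{v\text{ regular}\colon u*v\text{ is defined and is a normal form}\}\subset\mathscr R.
\]

\begin{prop}\label{finite}
There are only finitely many sets $\mathscr F(u)$, $u\in\mathscr R$.
\end{prop}
\begin{proof}
By \eqref{W1} and \eqref{W2}, Lemma~\ref{neck} applies at every index of a chain, with a uniform constant $B$. Define the {\it type} of $u$ to consist of its last $2L$ letters and, for each $y\in G$ with $|y|\le2(B+L)$, of two further data: the integer $|uy|-|u|$, and whether the normal form of $uy$ precedes $u$. There are finitely many types. Let $u,\tilde u\in\mathscr R$ have the same type. Let $v$ be regular, and suppose that $u*v=uv'$ is not a normal form. It suffices to show that $\tilde uv'$ is not a normal form.

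The normal form $w$ of $uv'$ passes within word distance $B+L$ of $u$. Both $u$ and $w$ are shortest, so this happens at an index within $B+L$ of $|u|$. Write $w=w_1w_2$, where $w_1$ has length $\min\{|u|,|w|\}$. Then $w_1$ is the normal form of $uy$ for some $y$ with $|y|\le2(B+L)$. Let $\tilde w_1$ be the normal form of $\tilde uy$. The word $\tilde w_1w_2$ represents the same element as $\tilde uv'$.

If $w$ is shorter than the word $uv'$, then $\tilde w_1w_2$ is shorter than $\tilde uv'$. Otherwise $|w_1|=|u|$ and $|\tilde w_1|=|\tilde u|$. Then either $w_1$ precedes $u$, and so $\tilde w_1$ precedes $\tilde u$, or else $y=1$ and $w_2$ precedes $v'$. In every case $\tilde w_1w_2$ precedes $\tilde uv'$.
\end{proof}

Consider the directed graph whose vertices are the sets $\mathscr F(u)$. For each prime $b\in\mathscr F(u)$ it has an edge labelled $b$ from $\mathscr F(u)$ to
\[
\mathscr F(u*b)=\{v\text{ regular}\colon b*v\in\mathscr F(u)\}.
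\]
A walk $e$ with labels $b_1,\dots,b_k$ spells the word $b_1*\dots*b_k\in\mathscr R$. We put $[e]=[b_1]\cdots[b_k]$, and note that $|[e]|=\sum_i|[b_i]|$. Every $x\in\mathscr R$ of length greater than $2L$ is spelled by a walk, which starts at the vertex given by the first $2L$ letters of $x$. By unique factorization and the uniqueness of normal forms, the map $e\mapsto[e]$ has fibres of bounded size.

\subsection{The induced pressure of a component}\label{s33}
A {\it component} is a maximal str
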